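\documentclass[aps,pra,onecolumn,amsmath,amssymb]{revtex4-2}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{Maximum number of atoms in the excited states of the two-dimensional attractive Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the rotationally symmetric stationary states of the two-dimensional Gross-Pitaevskii equation for trapped atoms with attractive interaction. For every number $k$ of radial nodes and every winding number $\ell$, there is exactly one state at each chemical potential below the corresponding level of the trap, and none otherwise. Along each branch the number of atoms is strictly monotonic, and it saturates from below at the norm of the free soliton with the same $k$ and $\ell$. These results hold for the harmonic trap and for a class of traps that contains all power laws. The proof rests on an identity that turns the second variation of the energy into a sum of positive terms.
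\end{abstract}

\maketitle

Experiments with lithium showed that a Bose-Einstein condensate of attracting atoms holds only a limited number of particles \cite{hulet}. Planar gases have since been prepared close to this limit, where they take the shape of the Townes soliton \cite{townes}. The mean-field description of such a gas is the two-dimensional Gross-Pitaevskii (GP) equation. Adhikari \cite{adh} integrated this equation numerically for a harmonic trap. He found that, as the chemical potential is lowered, the reduced number of atoms in the ground state grows and levels off near $1.85$. He also computed states with one radial node, and expected them to saturate at a larger value, which he left undetermined.

The ground state is now well understood. The limiting number is the norm of the Townes soliton \cite{wein,gs}, and in the harmonic trap the positive solution is unique at each chemical potential \cite{ho}. Uniqueness of the energy minimizer was proved for almost every admissible number of atoms in Ref.~\cite{gwzz}, and for numbers near the limit in Ref.~\cite{glw}. Very recently Bai \cite{bai} proved that the number of atoms is strictly monotonic along the whole ground-state branch, for the traps $x^2$ and $x^2+\epsilon x^4$. That proof uses the monotonic profile of the ground state and the fact that the linearized operator has only one negative eigenvalue. Both properties fail for states with nodes.

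Much less is known about the excited states. They have been constructed \cite{selem} and followed numerically \cite{herring}. Chen and Wang \cite{cw} proved that the radial state with a given number of nodes is unique in the harmonic trap at zero chemical potential, for all dimensions $d\ge2$ and all subcritical powers. Without a trap, uniqueness is known for the positive soliton \cite{kwong}, for nodeless vortices \cite{miz}, for radial solitons with nodes \cite{tang}, and for inverse-square potentials in $d\geq3$ \cite{lsz}. We know of no proof of uniqueness at all chemical potentials, of monotonicity, or of the sharp maximum number of atoms for any trapped branch with nodes. Here we prove all three in the plane, for any number of nodes and any winding number. The traps allowed include all power laws, which also extends the result of Ref.~\cite{bai} for the ground state.

We consider condensates of the form $\psi(x)e^{i\ell\theta}$, with $\psi$ real and $\ell=0,1,2,\ldots$, in the units of Ref.~\cite{adh}. The radius $x$ is measured in units of $\sqrt{\hbar/(m\omega)}$, the trap potential is $\hbar\omega V(x)/2$, and the chemical potential is $\hbar\omega\alpha$. For attractive interaction the GP equation is
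\begin{equation}\label{gp}
(h+\lambda)\psi=\psi^3,\qquad h=-\Delta_\ell+V,\qquad
\Delta_\ell=\frac1x\frac{d}{dx}x\frac{d}{dx}-\frac{\ell^2}{x^2},\qquad \lambda\equiv-2\alpha .
\end{equation}
Scalar products $\langle u,v\rangle$ and norms $\|u\|_p$ refer to the measure $x\,dx$ on $(0,\infty)$. We put
\begin{equation}\label{nI}
n=\|\psi\|_2^2,\qquad I=\|\psi\|_4^4 .
\end{equation}
The reduced number $n$ is related to the number of atoms $N$ by $n=\eta N$, where $\eta=m|g|/(\pi\hbar^2)$ and $g$ is the interaction strength.

We assume that $V$ is continuous on $[0,\infty)$ and twice continuously differentiable on $(0,\infty)$, that $V(0)=0$ and $V(\infty)=\infty$, and that
\begin{equation}\label{trap}
(x^\sigma V')'\ge0,\qquad \sigma=3\ \ \text{if }\ell=0,\qquad \sigma=5/3\ \ \text{if }\ell\ge1 .
\end{equation}
This implies $V'\ge0$, since otherwise $V'\le-c/x^\sigma$ near the origin and $V$ would be unbounded there. Consequently $(x^3V')'\geq0$ for every $\ell$. Condition (\ref{trap}) holds for $V=x^s$ with any $s>0$, for positive combinations of such powers, and more generally whenever $\nabla^2V\ge0$.

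Let $\cH_0$ and $\cH$ be the spaces of real functions with finite norms
\begin{equation}
\|u\|_{\cH_0}^2=\int_0^\infty\Big[u'^2+\Big(1+\frac{\ell^2}{x^2}\Big)u^2\Big]x\,dx,\qquad
\|u\|_{\cH}^2=\|u\|_{\cH_0}^2+\langle u,Vu\rangle .
\end{equation}
A \emph{state} is a nonzero solution $\psi\in\cH$ of eq.~(\ref{gp}), and its \emph{nodes} are its zeros in $(0,\infty)$. The eigenvalues of $h$ are denoted by $2\alpha_0<2\alpha_1<\cdots$. For $V=x^2$ one has $\alpha_k=2k+\ell+1$. A \emph{soliton} is a nonzero solution $Q\in\cH_0$ of the free equation
\begin{equation}\label{free}
(-\Delta_\ell+1)Q=Q^3 .
\end{equation}
We shall prove the following for all integers $k,\ell\ge0$ and every trap of the above class.

\medskip
(A) \emph{A state with $k$ nodes exists if and only if $\alpha<\alpha_k$. It is unique up to sign and depends smoothly on $\alpha$. The linearized operator $L=h+\lambda-3\psi^2$ has no kernel in $\cH$ and has exactly $k+1$ negative eigenvalues.}

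(B) \emph{Along this branch $dn/d\alpha<0$ everywhere, and $n\to0$ as $\alpha\to\alpha_k$.}

(C) \emph{Up to sign there is exactly one soliton $Q_{k\ell}$ with $k$ nodes, and $n\to n_{k\ell}\equiv\|Q_{k\ell}\|_2^2$ as $\alpha\to-\infty$. For every $\alpha<0$,}
\begin{equation}\label{encl}
n<n_{k\ell}<n+\frac{\langle\psi,(2V+xV')\psi\rangle}{4|\alpha|}.
\end{equation}

\medskip
Thus a state with $k$ nodes, winding number $\ell$ and reduced number $n$ exists if and only if $0<n<n_{k\ell}$, and it is then unique up to sign. The maximum does not depend on the trap. The case $k=1$, $\ell=0$, $V=x^2$ is the saturation anticipated in Ref.~\cite{adh}.

We use the following standard facts. The embeddings $\cH_0\subset L^4$ and $\cH\subset L^2$ are compact, and $xu^2(x)\le\|u\|^2_{\cH_0}$ \cite{strauss}. Smooth functions with compact support in $(0,\infty)$ are dense in $\cH_0$ and in $\cH$. A state or soliton is of class $C^4$ on $(0,\infty)$, and its nodes are simple. By elliptic regularity $\psi e^{i\ell\theta}$ is $C^1$ in the plane, so that $\psi'$ is bounded near the origin and $\psi=O(x)$ there if $\ell\ge1$. Finally, if a bounded continuous function is added to $h$, the eigenvalues remain simple and the eigenfunction with index $k=0,1,\ldots$ has exactly $k$ nodes \cite{weid}.

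First we show that nodes cannot be gained or lost at the origin or in the asymptotic region. Let $u_j\to u\neq0$ in $\cH_0$, where the $u_j$ are finite-energy solutions of
\begin{equation}\label{seq}
(-\Delta_\ell+F_j)u_j=\gamma_ju_j^3,\qquad 0\le\gamma_j\le1 .
\end{equation}
Suppose that $\gamma_j$ converges, and that the continuous functions $F_j$ converge uniformly on bounded sets. Suppose also that $F_j\ge-C$ everywhere and $F_j\ge1$ for $x\ge x_0$, with $C$ and $x_0$ independent of $j$. \emph{Then, for large $j$, $u_j$ and $u$ have the same finite number of nodes.}

To see this, let $z$ be a node of $u_j$. Let $\chi$ be the restriction of $u_j$ to $(z,\infty)$ if $z\ge x_0$, or to $(0,z)$ if $z$ is below a fixed small radius. We multiply eq.~(\ref{seq}) by $\chi$ and integrate, using in the second case the Poincar\'e inequality on a small disc. This gives $\|\chi\|_{\cH_0}^2\le2\|\chi\|_4^4$. By the Sobolev inequality $\|\chi\|_4\ge c>0$, with $c$ independent of $j$ and $z$. Since $u_j$ converges in $L^4$, all the nodes lie in one compact subinterval of $(0,\infty)$. On compact subintervals eq.~(\ref{seq}) gives convergence in $C^2$. The limit solves a second-order equation and has simple zeros, so the numbers of nodes agree. We refer to this as the \emph{conservation of nodes}. Applied to a constant sequence, it shows that every state and every soliton has finitely many nodes.

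Next we need some identities of Pohozaev type. Until further notice $\psi$ is either a state or a soliton. In the second case we take $V=0$ and $\lambda=1$, and read $\cH_0$ for $\cH$. Let $t=\ln x$, let a dot denote $d/dt$, and put
\begin{equation}
F=V+\lambda,\qquad W=2F+\dot V,\qquad \dot W=x^{-1}(x^3V')'\ge0 .
\end{equation}
In a trap $\dot W$ does not vanish identically, because $V$ is unbounded. Equation (\ref{gp}) becomes
\begin{equation}\label{gpt}
\ddot\psi=(\ell^2+x^2F-x^2\psi^2)\psi .
\end{equation}
We define
\begin{equation}\label{P}
P=\dot\psi^2+\tfrac12x^2\psi^4-(\ell^2+x^2F)\psi^2=\dot\psi^2-\psi\ddot\psi-\tfrac12x^2\psi^4 ,
\qquad\text{so that}\qquad \dot P=x^2\psi^2(\psi^2-W).
\end{equation}
As $\psi\in\cH$, the function $P$ is integrable in $t$, and tends to zero along suitable sequences $t\to\pm\infty$. Since $W$ is bounded below, we may integrate $\dot P$ and obtain
\begin{equation}\label{poh}
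I=2\lambda n+\langle\psi,(2V+xV')\psi\rangle .
\end{equation}

We shall need the positivity of one of the functions
\begin{equation}\label{R}
R_b=4P+(4-2b)\psi\dot\psi+(4-b^2)\psi^2 .
\end{equation}
For $\ell=0$ we choose $b=2$, so that $R_b=4P$. From eq.~(\ref{P}) one has $(P/x^2)^{\textstyle\cdot}=-2\psi'^2-\dot V\psi^2$. Integrating to infinity gives $P>0$.

For $\ell\ge1$ we choose $b=2/3$ and use the generalized Pohozaev function of Shioji and Watanabe \cite{sw},
\begin{equation}
J=x^{-2/3}\big(P+\tfrac23\psi\dot\psi+\tfrac29\psi^2\big),\qquad R_{2/3}=4x^{2/3}J+\tfrac83\psi^2 .
\end{equation}
By eqs.~(\ref{gpt}) and (\ref{P}),
\begin{equation}
\dot J=-x^{4/3}G\psi^2,\qquad G=\tfrac23F+xV'-\frac{4(\ell^2-1/9)}{3x^2}.
\end{equation}
The derivative of $\frac23F+xV'$ is $x^{-2/3}(x^{5/3}V')'\geq0$, so $G$ is strictly increasing. Now $J=O(x^{4/3})$ at the origin, and $J\to0$ along a sequence $t\to\infty$. We integrate $\dot J$ from $-\infty$ where $G\le0$, and from $+\infty$ where $G\ge0$, and find $J>0$. Hence, with these choices of $b$,
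\begin{equation}\label{Rpos}
R_b>0\quad\text{on }(0,\infty).
\end{equation}

We now come to the central step. The quadratic form of $L$ is
\begin{equation}
q(\phi)=\int\big[\dot\phi^2+(\ell^2+x^2F-3x^2\psi^2)\phi^2\big]dt ,
\end{equation}
and $q(\phi_1,\phi_2)$ denotes the associated bilinear form. The corresponding operator in the variable $t$ is $\cL=x^2L$. With $\zeta=\psi+\dot\psi$, eq.~(\ref{gpt}) and its derivative give the familiar relations
\begin{equation}\label{Lz}
\cL\psi=-2x^2\psi^3,\qquad \cL\zeta=-x^2W\psi .
\end{equation}
The $k$ nodes divide $(0,\infty)$ into $k+1$ nodal intervals. Let $\chi_0,\ldots,\chi_k\in\cH$ be the restrictions of $\psi$ to these intervals, and let
\begin{equation}
\cN={\rm span}\{\chi_0,\ldots,\chi_k\},\qquad
\cK=\{\phi\in\cH:\ \langle\phi,\chi_j\rangle=0\ \text{for all }j\} .
\end{equation}
Then $\cH=\cN\oplus\cK$. The $\chi_j$ have disjoint supports and $q(\chi_j)=-2\|\chi_j\|_4^4$, so $q$ is negative definite on $\cN$.

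A perturbation in $\cK$ preserves, to first order, the number of atoms in each nodal interval. It can therefore be described by a displacement of the fluid, as in the classical energy principles of hydrodynamics \cite{bfkk}. For $\phi\in\cK$ we define, away from the nodes,
\begin{equation}\label{xi}
y=x^2\psi^2,\qquad \xi=\frac1y\int_{-\infty}^t x^2\psi\phi\,dt,\qquad f=\dot\xi .
\end{equation}
Since $\dot y=2x^2\psi\zeta$, differentiation of $y\xi$ gives
\begin{equation}\label{phi}
\phi=2\xi\zeta+f\psi .
\end{equation}
A constant $\xi$ is a dilation, whose special role in two dimensions was pointed out in Ref.~\cite{pr}.

Suppose first that $\phi\in\cK$ is smooth with compact support in $(0,\infty)$. The integral in eq.~(\ref{xi}) vanishes near both ends and at each node $t_j$. Near a node $\psi=(t-t_j)p(t)$, with $p\in C^3$ and $p(t_j)\ne0$. The integral and $y$ are then both $(t-t_j)^2$ times a $C^3$ function, and this function is nonzero in the case of $y$. Hence $\xi$ extends to a $C^3$ function of compact support, and no boundary terms arise below. We use $\cL(au)=a\cL u-2\dot a\dot u-\ddot au$, which implies $q(au)=\int(u^2\dot a^2+a^2u\cL u)dt$. With eq.~(\ref{Lz}) and integration by parts we obtain
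\begin{align}
q(\xi\zeta)&=\int\big[\zeta^2f^2-\tfrac12W\dot y\,\xi^2\big]dt
=\int\big[\zeta^2f^2+Wy\xi f+\tfrac12\dot Wy\xi^2\big]dt,\\
q(\xi\zeta,f\psi)&=\int f\psi\big[-x^2W\psi\xi-2f\dot\zeta-\dot f\zeta\big]dt
=\int\big[-Wy\xi f+\tfrac12(\dot\psi\zeta-3\psi\dot\zeta)f^2\big]dt,\\
q(f\psi)&=\int\big[\psi^2\dot f^2-2x^2\psi^4f^2\big]dt .
\end{align}
In $q(\phi)=4q(\xi\zeta)+4q(\xi\zeta,f\psi)+q(f\psi)$ the terms containing $\xi f$ cancel, and there remains
\begin{equation}\label{q1}
q(\phi)=\int\Big\{\psi^2\dot f^2+\big[4\psi^2+4\psi\dot\psi+6(\dot\psi^2-\psi\ddot\psi)-2x^2\psi^4\big]f^2+2\dot Wy\xi^2\Big\}dt .
\end{equation}
For any constant $b$, one more integration by parts gives
\begin{equation}
\int\big[\psi\dot f+(2\dot\psi+b\psi)f\big]^2dt
=\int\Big\{\psi^2\dot f^2+\big[2(\dot\psi^2-\psi\ddot\psi)+2b\psi\dot\psi+b^2\psi^2\big]f^2\Big\}dt .
\end{equation}
Subtracting this from eq.~(\ref{q1}), and using eqs.~(\ref{P}) and (\ref{R}), we arrive at the identity
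\begin{equation}\label{key}
q(\phi)=\int\Big\{\big[\psi\dot f+(2\dot\psi+b\psi)f\big]^2+R_bf^2+2\dot Wy\xi^2\Big\}dt .
\end{equation}
By eq.~(\ref{Rpos}) every term on the right is nonnegative, whatever the number of nodes and the chemical potential.

The functions $\phi$ just considered are dense in $\cK$, because the $k+1$ constraints can be restored after approximation by adding small multiples of fixed bump functions, one in each nodal interval. Let $T$ be a compact set of values of $t$ containing no node. By eqs.~(\ref{xi}) and (\ref{phi}), convergence of $\phi$ in $\cH$ implies uniform convergence of $\xi$ and $f$ on $T$. Therefore
\begin{equation}\label{key2}
q(\phi)\ge\int_T\big[R_bf^2+2\dot Wy\xi^2\big]dt\qquad\text{for all }\phi\in\cK .
\end{equation}
If $q(\phi)=0$, then $f=0$, so $\xi$ is constant on each nodal interval and $\phi=2\xi\zeta$ there. At a node $\phi$ is continuous and $\zeta=\dot\psi\ne0$, so all these constants are equal. In a trap the last term of eq.~(\ref{key2}) forces the common constant to vanish. We conclude that \emph{for a state $q$ is positive definite on $\cK$. For a soliton it is nonnegative on $\cK$, and can vanish there only on multiples of $\zeta$.} In particular, for a state $L$ has exactly $k+1$ negative eigenvalues.

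Now let $w\in\cH$ solve $Lw=-\kappa\psi$ for some real $\kappa$, and write $w=w_\cN+w_\cK$. We take the scalar product with $w_\cK-w_\cN$. Since $\psi\in\cN$ is orthogonal to $w_\cK$, this gives
\begin{equation}\label{slope}
\kappa\langle\psi,w\rangle=q(w_\cK)-q(w_\cN).
\end{equation}
For a state the right side is positive unless $w=0$. The choice $\kappa=0$ shows that $L$ has no kernel. For a soliton and $\kappa=0$ we find that $w$ is a multiple of $\zeta$. As $L\zeta=-2Q\neq0$, again $w=0$. Thus every state and every soliton is nondegenerate.

Next we construct the branches, using the known strategy of proving uniqueness by nondegeneracy and continuation (see, e.g., Ref.~\cite{fl}). From here on $\psi$ is a state. Equation (\ref{gp}) can be written as
\begin{equation}\label{fix}
\psi=(h+1)^{-1}\big[\psi^3+(1-\lambda)\psi\big].
\end{equation}
The right side is a smooth compact map from $\cH\times\mathbb R$ to $\cH$, so bounded sets of solutions are relatively compact. By nondegeneracy, the Fredholm alternative and the implicit function theorem, every state lies on a locally unique smooth curve of states $\psi_\lambda$. The derivative $w=\partial_\lambda\psi_\lambda$ satisfies $Lw=-\psi$. Equation (\ref{slope}) with $\kappa=1$, and the relation $-n=\langle Lw,\psi\rangle=-2\langle w,\psi^3\rangle$, then give
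\begin{equation}\label{mono}
\frac{dn}{d\lambda}=2\langle\psi,w\rangle>0,\qquad \frac{dI}{d\lambda}=2n>0 .
\end{equation}
Multiplying eq.~(\ref{gp}) by $\psi$ we also have
\begin{equation}\label{neh}
\|\psi\|_\cH^2=I+(1-\lambda)n .
\end{equation}

Take any state with $k$ nodes, and let $(\lambda_-,\lambda_+)$ be the maximal interval of its curve. The number of nodes is conserved along the curve. Each $\psi_\lambda$ is an eigenfunction of $h-\psi_\lambda^2$ with $k$ nodes and eigenvalue $-\lambda$. The min-max principle gives $-\lambda<2\alpha_k$, that is, $\alpha<\alpha_k$. In particular $\lambda_-$ is finite.

As $\lambda$ decreases to $\lambda_-$, the states stay bounded in $\cH$ by eqs.~(\ref{mono}) and (\ref{neh}). A nonzero limit point would be a state, and the curve could be continued through it. Hence $\psi_\lambda\to0$. By eq.~(\ref{fix}), a subsequence of $\psi_\lambda/\|\psi_\lambda\|_\cH$ converges in $\cH$ to an eigenfunction of $h$ with eigenvalue $-\lambda_-$. By the conservation of nodes this eigenfunction has $k$ nodes, so $\lambda_-=-2\alpha_k$.

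Let $\varphi_k$ be this eigenfunction, normalized in $L^2$. The eigenvalue is simple, so by the Crandall-Rabinowitz theorem \cite{cr} the nonzero solutions near $(0,-2\alpha_k)$ form a single smooth curve,
\begin{equation}
\psi=s\varphi_k+O(s^2),\qquad \lambda=-2\alpha_k+s^2\|\varphi_k\|_4^4+O(s^3).
\end{equation}
The second formula follows by projecting eq.~(\ref{gp}) on $\varphi_k$. These solutions have $k$ nodes for small $s\neq0$, which proves existence. For each $\lambda$ slightly above $-2\alpha_k$ there is just one pair $\pm\psi$ of them. Any two maximal curves of states with $k$ nodes therefore agree, up to sign, near $\lambda_-$. By local uniqueness they agree everywhere.

To find $\lambda_+$, note that $\langle\psi,F\psi\rangle\le I$ and $1-F\le1+2\alpha_k-V$. Hence
\begin{equation}
n\le I+\langle\psi,(1+2\alpha_k-V)_+\psi\rangle\le\tfrac32I+\tfrac12\|(1+2\alpha_k-V)_+\|_2^2 ,
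\end{equation}
where the subscript $+$ denotes the positive part. Together with $dI/d\lambda=2n$, this bounds $I$, $n$ and $\|\psi\|_\cH$ on bounded intervals of $\lambda$. As $n$ is increasing, a limit point at a finite $\lambda_+$ would be nonzero, and the curve could be continued. Hence $\lambda_+=\infty$. This proves (A) and (B).

We turn to the limit of large negative chemical potential. For $\lambda>0$ put $\epsilon=1/\lambda$ and $\psi_\lambda(x)=\sqrt\lambda\,U_\epsilon(\sqrt\lambda\,x)$. Then
\begin{equation}\label{scaled}
(-\Delta_\ell+1+V_\epsilon)U_\epsilon=U_\epsilon^3,\qquad V_\epsilon(x)=\epsilon V(\sqrt\epsilon\,x),\qquad
\|U_\epsilon\|_2^2=n,\qquad\|U_\epsilon\|_4^4=I/\lambda ,
\end{equation}
and $V_\epsilon\to0$ uniformly on bounded sets as $\epsilon\to0$. By eqs.~(\ref{poh}) and (\ref{mono}),
\begin{equation}\label{dec}
\frac{d}{d\lambda}\frac I\lambda=\frac{2\lambda n-I}{\lambda^2}<0 .
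\end{equation}
Since $\|U_\epsilon\|_{\cH_0}^2\le\|U_\epsilon\|_4^4$, the family $U_\epsilon$ is bounded in $\cH_0$ as $\epsilon\to0$. By the Sobolev inequality it is also bounded away from zero in $L^4$. A subsequence converges, weakly in $\cH_0$ and strongly in $L^4$, to a soliton $Q$. Moreover
\begin{equation}\label{strong}
\limsup\|U_\epsilon\|_{\cH_0}^2\le\lim\|U_\epsilon\|_4^4=\|Q\|_4^4=\|Q\|_{\cH_0}^2 ,
\end{equation}
so the convergence is strong in $\cH_0$. By the conservation of nodes $Q$ has $k$ nodes.

Conversely, let $Q$ be any soliton with $k$ nodes. We show that it is the limit of the branch. The operators $\Gamma_\epsilon=(-\Delta_\ell+1+V_\epsilon)^{-1}$, with $V_0=0$, are uniformly bounded from $L^{4/3}$ to $\cH_0$. Suppose that $\epsilon_j\to0$ and that $v_j\to v$ weakly in $L^{4/3}$. Testing with functions of compact support shows that $\Gamma_{\epsilon_j}v_j\to\Gamma_0v$ weakly in $\cH_0$, and hence strongly in $L^4$. The same holds for $\Gamma_0v_j$. It follows that $\Gamma_\epsilon\to\Gamma_0$ in the norm of operators from $L^{4/3}$ to $L^4$.

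The operator $A=1-3\Gamma_0Q^2$ is invertible on $L^4$, by the Fredholm alternative and the nondegeneracy of $Q$. Consider the map
\begin{equation}
U\mapsto U-A^{-1}(U-\Gamma_\epsilon U^3).
\end{equation}
Its derivative is $3A^{-1}(\Gamma_\epsilon U^2-\Gamma_0Q^2)$, and it moves $Q$ by a distance that tends to zero with $\epsilon$. For small $\epsilon$ it is therefore a contraction of a fixed small ball about $Q$ in $L^4$, and its fixed point tends to $Q$. This fixed point solves the differential equation in (\ref{scaled}). As in eq.~(\ref{strong}) it converges in $\cH_0$, so it has $k$ nodes for small $\epsilon$. By (A) it equals $\pm U_\epsilon$.

Thus $U_\epsilon$ converges, up to sign, to every soliton with $k$ nodes. There is consequently only one pair $\pm Q_{k\ell}$, and $n\to n_{k\ell}$. By eq.~(\ref{poh}) applied to the soliton, $I/\lambda\to\|Q_{k\ell}\|_4^4=2n_{k\ell}$. The monotonicities (\ref{mono}) and (\ref{dec}) give $n<n_{k\ell}<I/(2\lambda)$, which by eq.~(\ref{poh}) is eq.~(\ref{encl}). This proves (C).

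For the ground state these results settle the uniqueness of the energy minimizer in all our traps with strictly increasing $V$, and in particular for every $V=x^s$. The GP energy has a minimizer for each $n<n_{00}$ \cite{gs}. By strict rearrangement and the diamagnetic inequality \cite{ll}, any minimizer is a constant phase times a nodeless state with $\ell=0$. By (A) and (B), that state is determined by $n$.

For the harmonic trap more can be said. Let $X=\|x\psi\|_2^2=n\langle x^2\rangle$, where $\langle x^2\rangle$ is the mean square radius. Equation (\ref{poh}) reads $I=2\lambda n+4X$. Differentiating it and using eq.~(\ref{mono}) we obtain
\begin{equation}\label{sum}
\frac{dX}{d\lambda}=-\frac\lambda2\frac{dn}{d\lambda},\qquad
\frac{d\langle x^2\rangle}{dn}=-\frac{I}{4n^2}<0 .
\end{equation}
On every branch the condensate therefore shrinks as atoms are added, as seen in Ref.~\cite{adh} for $\ell=0$ and $k=0,1$.

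The rate of saturation also follows. The bound $xU_\epsilon^2\le\|U_\epsilon\|_{\cH_0}^2$ gives $U_\epsilon^2\le1/2$ outside a fixed radius, for all small $\epsilon$. There the maximum principle gives $|U_\epsilon|\le Ce^{-x/2}$, with $C$ independent of $\epsilon$. Hence $\lambda X=\|xU_\epsilon\|_2^2\to C_{k\ell}\equiv\|xQ_{k\ell}\|_2^2$. Integrating the first relation in (\ref{sum}) we find
\begin{equation}\label{rate}
n_{k\ell}-n=\frac{2X(\lambda)}{\lambda}-2\int_\lambda^\infty\frac{X(\lambda')}{\lambda'^2}\,d\lambda'
=\frac{C_{k\ell}}{4\alpha^2}\,[1+o(1)],\qquad\alpha\to-\infty .
\end{equation}
In terms of the density $\rho=n/\langle x^2\rangle$ used in Ref.~\cite{adh}, this is $n_{k\ell}-n\sim n_{k\ell}^4/(C_{k\ell}\rho^2)$.

It is instructive to compare with the published data. Table 1 of Ref.~\cite{adh} lists $n=1.8319$ and $\langle x^2\rangle=0.1385$ for the ground state at $\alpha=-4$. With these entries eq.~(\ref{encl}) places $n_{00}$ between $1.83$ and $1.90$. The asymptotic formula (\ref{rate}), in the form $n_{00}\approx n[1+\langle x^2\rangle/(2|\alpha|)]$, gives $1.864$. The known numerical value is $n_{00}\approx1.862$ \cite{wein}, which corresponds to about $18{,}600$ atoms for $\eta=0.0001$.

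The excited states hold more atoms. The restriction $\chi_j$ of $Q_{k\ell}$ to a nodal interval satisfies $\|\chi_j\|_4^4=\|\chi_j\|_{\cH_0}^2$. The sharp Gagliardo-Nirenberg inequality \cite{wein}, $\|u\|_4^4\le(2/n_{00})\|u'\|_2^2\|u\|_2^2$, then gives $\|\chi_j\|_4^4\ge2n_{00}$. Summing over the intervals, we obtain the simple bound $n_{k\ell}\ge(k+1)n_{00}$.

To summarize, the rotationally symmetric states of the attractive two-dimensional GP equation form one branch for each pair $(k,\ell)$. The branch starts at the linear level $\alpha_k$, has no turning point in the chemical potential or in the number of atoms, and concentrates on the soliton $Q_{k\ell}$. It carries each number of atoms $N<n_{k\ell}/\eta$ exactly once, and no other. The essential step is the identity (\ref{key}), which shows that the energy increases, to second order, under every real radial perturbation that keeps the population of each nodal interval fixed. Our statements about $L$ concern perturbations with the same winding number, and do not imply dynamical stability of the excited states. The repulsive case is not treated here.

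\end{document}
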